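\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator{\BUC}{BUC}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ep}{\epsilon}

\title[Nonconvex Hamilton-Jacobi equations in independent media]{Slow Convergence and Failure of Homogenization for Nonconvex Hamilton-Jacobi Equations in Independent Media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the quantitative theory of stochastic homogenization does not extend to general nonconvex Hamilton-Jacobi equations, even for i.i.d.\ potentials. For a uniformly distributed potential, convergence is slower than every power of $\ep$ for an open set of coercive Hamiltonians, which includes polynomials. For a Bernoulli potential and a small perturbation of a convex Hamiltonian, the error is at least a negative power of $\log\log\log(1/\ep)$ in dimensions three and higher, and of $\log\log(1/\ep)$ in the plane. Without coercivity, homogenization itself fails: a uniformly parabolic equation with an explicit, arbitrarily small, analytic Hamiltonian does not homogenize in any bounded nondeterministic i.i.d.\ potential.
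\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the behavior, for small $\ep$, of the solutions of
\begin{equation}\label{hj}
\left\{\begin{array}{ll} u^\ep_t+H(Du^\ep)=V(\frac{x}{\ep}) & \textrm{on}\;\;\R^n\times(0,\infty),\\ u^\ep=u_0 & \textrm{on}\;\;\R^n\times\{0\},\end{array}\right.
\end{equation}
and of its viscous counterpart. The Hamiltonian $H$ is not convex, and the potential
\begin{equation}\label{pot}
V(y)=\sum_{z\in\Z^n}\xi_z\,\varphi(y-z)
\end{equation}
is built from a fixed bump $\varphi$ and bounded i.i.d.\ variables $\xi_z$. The hypotheses are listed in Section 2. We write $u^\ep_p$ for the solution with $u_0(x)=p\cdot x$.

The counterexamples to nonconvex homogenization recalled below rely on long-range correlations, while the positive results under a finite range of dependence come with algebraic error estimates. One might therefore expect independence to replace convexity in both the qualitative and the quantitative theory. We prove three results which limit this expectation.

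First, algebraic rates fail, and the failure is stable under perturbation of $H$. Let $n\geq2$ and let the $\xi_z$ be uniform on $[0,1]$. For each $\alpha\in(0,1)$ there are a nonempty open set of coercive Hamiltonians, containing polynomials, and a ball of slopes $p$ for which $u^\ep_p$ converges almost surely to a deterministic plane $p\cdot x-t\overline H(p)$ and yet, for all small $\ep$,
\begin{equation}\label{intro1}
|u^\ep_p(0,1)+\overline H(p)|\geq\exp(-|\log\ep|^\alpha).
\end{equation}
This is Proposition \ref{main1}.

Second, the convergence can be far slower than (\ref{intro1}). Let the $\xi_z$ be Bernoulli variables with a fixed small parameter. For each $m$ there is a coercive $H$, arbitrarily close in $C^m$ to a convex Hamiltonian, such that almost surely, for \emph{every} nonzero $u_0\in C^2_c(\R^n)$ and all small $\ep$,
\begin{equation}\label{intro2}
\sup_{\R^n\times[0,1]}(\underline u-u^\ep)\geq\left\{\begin{array}{ll} c\,(\log\log\log\frac1\ep)^{-4(m+1)} & \textrm{if}\;\;n\geq3,\\[3pt] c\,(\log\log\frac1\ep)^{-\alpha} & \textrm{if}\;\;n=2.\end{array}\right.
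\end{equation}
Here $\alpha>0$ may be prescribed, and $\underline u=\liminf_{\ep\to0}u^\ep$ is the only candidate for a homogenized solution. This is Proposition \ref{main2}.

Third, independence and uniform ellipticity do not imply homogenization if coercivity is dropped. Let $n\geq1$, let the $\xi_z$ have any bounded nondegenerate law, with mean $\overline\xi$, and normalize $\int\varphi=1$. For small $a>0$ consider
\begin{equation}\label{intro3}
u^\ep_t-\ep\Delta u^\ep+a\sin\big(\log\log(3+|Du^\ep|^2)\big)=V(\tfrac x\ep).
\end{equation}
For each $c\in[-a,a]$ there is a deterministic sequence $\ep_j\to0$ along which $u^{\ep_j}\to u_0+(\overline\xi-c)t$ almost surely. Hence $u^\ep$ does not converge, even in law. This is Proposition \ref{main3}.

The estimates (\ref{intro1}) and (\ref{intro2}) have a common cause. If the slopes on a sphere can advance at a certain speed, then a single favorable patch of the medium emits a cone, and all slopes inside the sphere eventually advance at that speed. We arrange balls $K_0,K_1,\ldots$ of slopes like a row of overlapping coins, and make $H$ small on the part of $\partial K_i$ not covered by $K_{i-1}$. The ball $K_i$ can then be accelerated only after $K_{i-1}$. Heuristically, a cone for $K_i$ needs a cone for $K_{i-1}$ in each dyadic annulus around its tip. If the latter has probability $e^{-N}$, it becomes typical only after about $N$ annuli, so the former has probability $e^{-cN^2}$. Thus $K_i$ is accelerated only at a scale which is triply exponential in $i$. To prove this, we follow a point where a subsolution is touched from above, and show that it can be steered away from the defects of the medium at the cost of one ball per scale.

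Homogenization of convex equations in stationary ergodic media is due to Souganidis \cite{S} and Rezakhanlou and Tarver \cite{RT}, and in the viscous case to Lions and Souganidis \cite{LS} and Kosygina, Rezakhanlou and Varadhan \cite{KRV}. Fehrman \cite{F} treated convex monotone systems. Ziliotto \cite{Z} showed that convexity cannot simply be removed. Further counterexamples were given by Feldman and Souganidis \cite{FS}, Feldman, Fermanian and Ziliotto \cite{FFZ} and Jin \cite{J}. All of these use media with structures of unbounded size.

Under a finite range of dependence, Armstrong, Cardaliaguet and Souganidis \cite{ACS} proved an algebraic rate for level-set convex Hamiltonians. They also showed that, at the minimum of $\overline H$, the rate can be arbitrarily slow if the law of the medium has a thin tail, and that a polynomial lower bound on this tail restores an algebraic rate. The uniform and Bernoulli potentials satisfy such a bound, so (\ref{intro1}) and (\ref{intro2}) have a different origin. Beyond convexity, homogenization with a rate was obtained by Armstrong and Cardaliaguet \cite{AC} for positively homogeneous Hamiltonians, in \cite{FS} for strictly star-shaped sublevel sets, and by Davini, Saona and Ziliotto \cite{DSZ} for noncoercive Hamiltonians with oriented dynamics. Our results show that some structural hypothesis is necessary for such rates.

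Several ingredients have precedents. The flattening of a nonconvex Hamiltonian by a potential was observed by Armstrong, Tran and Yu \cite{ATY} and Qian, Tran and Yu \cite{QTY}. The gluing in Section 4 is a variant of the perturbed test function method of Evans \cite{E}. The hierarchy in Section 6 adapts the sparsity arguments of G\'acs \cite{G}, and the iterated logarithms are reminiscent of bootstrap percolation, see Cerf and Manzo \cite{CM}. Opposite effects dominating on alternating scales, as in (\ref{intro3}), are the basis of \cite{Z}, where the alternation is built into the medium.

For coercive equations our results are lower bounds on the error. We do not prove matching upper bounds, or that the limit in (\ref{intro2}) exists. The slopes in (\ref{intro1}) lie in a flat piece of $\overline H$, and we make no claim about slopes where $\overline H$ is strictly monotone.

Section 2 contains the notation and hypotheses. The chain of balls is constructed in Section 3, and its limiting speed is estimated in Section 4. Sections 5 and 6 give the deterministic and probabilistic parts of the steering argument. We prove (\ref{intro1}) and (\ref{intro2}) in Section 7. Section 8, which can be read independently of Sections 3--7, treats (\ref{intro3}).

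\section{Preliminaries}

\subsection{Notation}

The standard basis of $\R^n$ is $e_1,\ldots,e_n$. We write $B_r(x)$ for an open ball, $B_r=B_r(0)$, and $[p,q]$ for a closed segment, possibly reduced to a point. Differential inequalities are understood in the viscosity sense. Constants $C$ and $c$ may differ between occurrences.

\subsection{The random medium}

The potential is always of the form (\ref{pot}), with $\varphi\geq0$ Lipschitz and compactly supported. Its law is invariant and ergodic under translations by $\Z^n$. In Sections 3--7 we take $n\geq2$ and use one of two media.
\begin{itemize}
\item[(U)] The $\xi_z$ are uniform on $[0,1]$, and $\varphi(y)=\prod_{i\leq n}(1-|y_i|)_+$.
\item[(B)] $\PP(\xi_z=1)=\rho=1-\PP(\xi_z=0)$ with $\rho>0$, and $\varphi(y)=\sin^2(\pi y_n)1_{[0,1]}(y_n)\prod_{i<n}(1-|y_i|)_+$.
\end{itemize}
In both cases $0\leq V\leq V^*\leq1$, where $V^*=\sum_z\varphi(\cdot-z)$ equals $1$ for (U) and $\sin^2(\pi y_n)$ for (B).

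We will use that a finite, stationary, uniformly Lipschitz field $\chi$ satisfies $\chi(y)=o(|y|)$ almost surely. Indeed, choose $C$ with $\PP(|\chi(0)|\leq C)>0$. By the ergodic theorem, every $y$ is within distance $o(|y|)$ of a site where $|\chi|\leq C$.

\subsection{The assumptions}

Except in Section 8, we assume that
\begin{equation}\label{steady}
H\;\textrm{is locally Lipschitz and}\;H(p)\to\infty\;\textrm{as}\;|p|\to\infty.
\end{equation}
We use the following standard facts (see \cite{Ba,CIL}). For Lipschitz $u_0$, (\ref{hj}) has a unique Lipschitz solution, whose Lipschitz constant is bounded independently of $\ep$ and $\xi$. The comparison principle and finite speed of propagation hold. For bounded $\mu$, the subsolutions of $H(Dw)\leq V+\mu$ have a common Lipschitz constant, and a finite-valued supremum of subsolutions is a subsolution. Adding to a subsolution a function with Lipschitz constant $\delta\leq C$ increases $\mu$ by at most $C\delta$, as one sees by mollifying the added function.

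\section{The Chain of Balls}

Let $\theta>0$ be small and $i_0$ large. We consider the radii
\begin{equation}\label{radii}
\begin{array}{lll}
\sigma_i=1, & 0\leq i\leq J, & \textrm{for (U)},\\
\sigma_i=(i+i_0)^{-2}, & i\geq0, & \textrm{for (B) with}\;n\geq3,\\
\sigma_i=(1+\theta)^{-i-i_0}, & i\geq0, & \textrm{for (B) with}\;n=2.
\end{array}
\end{equation}
In each case $1\leq\sigma_{i-1}/\sigma_i\leq1+\theta$. Let $\nu=e_2$ if $n=2$, and $\nu=(e_{n-1}+e_n)/\sqrt2$ if $n\geq3$. Define
$$c_i=\Big(\sum_{l>i}\sigma_l\Big)e_1+3\sigma_i\nu,\qquad K_i=\overline B_{\sigma_i}(c_i),\qquad M_0=\partial K_0,\qquad M_i=\partial K_i\setminus\intr K_{i-1}.$$
The Hamiltonians will be small on the sets $M_i$.

We also need polygonal paths which avoid these sets. With $\langle s,t\rangle_i=c_i+\sigma_i(se_1+t\nu)$, let
$$q_i=\langle-\tfrac45,0\rangle_i,\qquad h_i^\pm=\langle\tfrac14,\pm\tfrac9{10}\rangle_i,\qquad g_i=\langle\tfrac12,-\tfrac{89}{100}\rangle_i,\qquad\Gamma_i=[q_i,h_i^+]\cup[q_i,h_i^-].$$
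Thus $\Gamma_i$ is a V-shaped path in the crescent $K_i\setminus K_{i-1}$, and $g_i$ lies just outside the chain, in the notch between $K_i$ and $K_{i-1}$. For $i\geq1$ define a path $\Sigma_i$ from $g_i$ to a point $f_i$ as follows.
\begin{itemize}
\item For (U), $f_i=g_i$ and $\Sigma_i=\{g_i\}$.
\item For (B) with $n\geq3$, $f_i=\langle\frac12,-4\rangle_i$ and $\Sigma_i=[g_i,f_i]$.
\item For (B) with $n=2$, $f_i=-\sigma_i(e_1+e_2)$ and $\Sigma_i=[g_i,\langle\frac12,-4\rangle_i]\cup[\langle\frac12,-4\rangle_i,f_i]$.
\end{itemize}
Set $T_0=\Gamma_0$ and $T_i=\Gamma_i\cup\Sigma_i$ for $i\geq1$. Let $\widehat T_i$ be the closed $\sigma_i/100$-neighborhood of $T_i$, and $\widehat M_i$ the closed $\sigma_i/1000$-neighborhood of $M_i$. The diameter of $T_i$ is at most $C(\theta)\sigma_i$. For (B),
\begin{equation}\label{quadrant}
\textrm{the last two coordinates are positive on each}\;\widehat M_l\;\textrm{and negative at each}\;f_i.
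\end{equation}
When $n=2$, both statements use that $\sum_{l>i}\sigma_l=\sigma_i/\theta$.

\begin{prop}\label{geom}
If $\theta$ is sufficiently small, then $\widehat T_i\cap\widehat M_l=\emptyset$ for all $i$ and $l$ and, for $i\geq1$,
\begin{equation}\label{hull}
q_{i-1}\in\conv\{q_i,h_i^+,h_i^-\}\qquad\textrm{and}\qquad g_i\in\conv\{h_i^+,h_i^-,h_{i-1}^+,h_{i-1}^-\}.
\end{equation}
\end{prop}

\begin{proof}
Suppose first that all radii equal one, so that $c_l=\langle i-l,0\rangle_i$. Then $q_{i-1}=\langle\frac15,0\rangle_i$ and $h^\pm_{i-1}=\langle\frac54,\pm\frac9{10}\rangle_i$. The points in (\ref{hull}) therefore lie in the relative interiors of the triangle and the rectangle in question.

On $\Gamma_i$ we have $|p-c_i|\leq0.94$, and $|p-c_l|\geq1.17$ for $l<i$. For $l>i$, a point of $M_l$ satisfies $(p-c_l)\cdot e_1\leq\frac12$, and hence $|p-c_i|\geq1$. The segment $[g_i,\langle\frac12,-4\rangle_i]$ is at distance more than $1.02$ from every center. So $\Gamma_i$ and this segment are at distance at least $1/50$ from every $M_l$.

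In general, all centers and paths lie in the plane spanned by $e_1$ and $\nu$. After translation by $-c_i$ and division by $\sigma_i$, the sets with indices $|l-i|\leq10$ converge to the configuration above as $\theta\to0$, uniformly in $i$. This proves (\ref{hull}), and the separation for these indices. If $|l-i|>10$, then $|(c_l-c_i)\cdot e_1|\geq5\max(\sigma_i,\sigma_l)$, which again gives the separation. Finally, $p\cdot\nu=-\sigma_i$ on the additional segment used when $n=2$, while $p\cdot\nu>0$ on $\widehat M_l$.
\end{proof}

\section{The Limiting Speed}

For $\mu\in\R$, let $Q(\mu)$ be the set of $p\in\R^n$ such that, for each $\delta>0$, there is almost surely a Lipschitz function $\chi$ with
\begin{equation}\label{subcor}
H(p+D\chi)\leq V+\mu+\delta\;\;\textrm{on}\;\;\R^n,\qquad\chi\leq0,\qquad\chi(y)=o(|y|).
\end{equation}
Define $Q^*(\mu)$ in the same way, with $V^*$ in place of $V$. If $p\in Q(\mu)$, comparison with $p\cdot x+\ep\chi(x/\ep)-(\mu+\delta)t$ shows that, almost surely,
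\begin{equation}\label{lower}
\liminf_{\ep\to0}u^\ep_p(x,t)\geq p\cdot x-\mu t\quad\textrm{locally uniformly.}
\end{equation}

\begin{prop}\label{fill}
Assume (\ref{steady}). If a closed ball $K$ satisfies $K\subset Q^*(\mu)$ and $\partial K\subset Q(\mu)$, then $K\subset Q(\mu)$.
\end{prop}

\begin{proof}
Let $K=\overline B_\sigma(a)$ and fix $\delta\in(0,\frac12)$. The constants $C$ below do not depend on $\delta$. Put
$$\psi_R(y)=a\cdot y-\sigma(R^2+|y|^2)^{1/2}.$$
Then $D\psi_R(y)=D\psi_1(y/R)\in K$, and there is $A\geq1$ such that $D\psi_1$ is within $\delta$ of $\partial K$ outside $B_A$. We may therefore choose finitely many $p_i\in K$, and nonempty sets $E_i$ covering $\R^n$, such that $|D\psi_1-p_i|\leq2\delta$ on $E_i$ and each index is of one of two kinds. An outer index has $p_i\in\partial K$, and an inner index has $E_i\subset B_A$. Let $\chi_i$ satisfy (\ref{subcor}) for $p_i$, with the potential $V$ for outer indices and $V^*$ for inner ones.

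There is a deterministic $R$ such that, with positive probability, the $\chi_i$ can be chosen with $\chi_i(y)\geq-\delta^2(R+|y|)$. On this event define
$$W=\psi_R+\max_i\big(\chi_i-\delta\dist(\cdot,RE_i)\big).$$
If $i$ attains the maximum at $y$, then $\dist(y,RE_i)\leq\delta(R+|y|)$. Since $|D^2\psi_R(y)|\leq C/(R+|y|)$, it follows that $|D\psi_R(y)-p_i|\leq C\delta$. If $i$ is inner, it also follows that $|y|\leq3AR$. Near $y$, the function $W$ is thus a maximum of functions which differ from $p_i\cdot z+\chi_i(z)$ by $C\delta$-Lipschitz terms. Therefore
$$H(DW)\leq V^*+\mu+C\delta\;\;\textrm{on}\;\;\R^n,\qquad H(DW)\leq V+\mu+C\delta\;\;\textrm{on}\;\;\R^n\setminus\overline B_{3AR}.$$
Moreover, $W(y)\leq a\cdot y-\sigma|y|\leq p\cdot y$ for every $p\in K$.

Replace the finitely many $\xi_z$ which affect $\overline B_{3AR}$ by independent copies conditioned to be at least $1-\delta$. The new potential is at least $V-\delta$ everywhere and at least $V^*-\delta$ on $\overline B_{3AR}$. Its law is absolutely continuous with respect to that of $V$. So, for $p\in K$, with positive probability there is a solution of $H(Dw)\leq V+\mu+C\delta$ on $\R^n$ lying below $p\cdot y$.

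This event is translation invariant and hence has probability one. Write the largest such solution as $p\cdot y+\chi(y)$. Then $\chi\leq0$ is finite, stationary and uniformly Lipschitz, so $\chi(y)=o(|y|)$. All events used here are measurable, since the existence of a subsolution between two given continuous functions is a closed condition on $\xi$ in the product topology. As $\delta$ is arbitrary, $p\in Q(\mu)$.
\end{proof}

\begin{prop}\label{chainfill}
Assume (\ref{steady}). If $H\leq\mu$ on $M_i$ and $K_i\subset Q^*(\mu)$ for all $i\leq j$, then $K_j\subset Q(\mu)$.
\end{prop}

\begin{proof}
Taking $\chi=0$ shows that $M_i\subset Q(\mu)$. Since $\partial K_0=M_0$ and $\partial K_i\subset M_i\cup K_{i-1}$, the claim follows from Proposition \ref{fill} by induction.
\end{proof}

\section{The Displacement of Contact Points}

This section is deterministic and involves no equation. Let $Z\subset\R^n$ be closed and $w$ continuous. We say that $w$ has a \emph{$(\tau,r)$-contact with slope $p$} at $y\in Z$ if
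$$w(z)\leq w(y)+p\cdot(z-y)+\frac\tau r|z-y|^2\quad\textrm{for all}\;\;z\in Z\cap\overline B_r(y).$$
The property persists if $\tau$ is increased or $r$ is decreased. A slope $f$ is \emph{excluded} in a set if $z\mapsto w(z)-f\cdot z$, restricted to $Z$, has no local maximum in that set.

Given $S\subset\R^n$, an \emph{$S$-route} is a sequence $p_0,\ldots,p_N$, with $1\leq N\leq10$, in which each $p_l$ with $l\geq1$ is either a convex combination of earlier terms or is joined to an earlier term by a segment contained in $S$. We require the last term to be of the second kind.

The next proposition moves a contact point into a prescribed annulus. The convex combinations in a route need not be reached within $S$, and this is what will allow us to jump over the sets $M_i$.

\begin{prop}\label{move}
For each $b\geq1$ there is $C(b)$ with the following property. Let $\sigma,s>0$, $\tau\in(0,1)$ and $\Lambda\geq C(b)\tau^{-12}$, and let $p_0,\ldots,p_N$ be an $S$-route in $\overline B_{b\sigma}(p_0)$. Suppose that $w$ has a $(\tau\sigma,\Lambda s)$-contact with slope $p_0$ at $y$, and that $p_N$ is excluded in $\overline B_s(y)$. Then $w$ has a $(\tau\sigma,s)$-contact, with slope within $8\tau\sigma$ of $S$, at a point $y'$ satisfying $s<|y'-y|\leq\Lambda s/2$.
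\end{prop}

\begin{proof}
After subtracting an affine function and rescaling, we have $y=0$, $w(0)=0$, $p_0=0$ and $\sigma=s=1$. Suppose that the conclusion fails. Let $w_0=\max_{Z\cap\overline B_1}w\geq0$ and $r_l=(\tau/10b)^l\Lambda$. By the choice of $C(b)$, each $r_l$ exceeds any prescribed multiple of $b^2\tau^{-2}$. We claim that, for each $l\leq N$,
\begin{equation}\label{dominate}
w(z)\leq w_0+b+p_l\cdot z+\tau|z|\quad\textrm{on}\;\;Z\cap\overline B_{r_l}.
\end{equation}
This holds for $l=0$ and is preserved by convex combinations. So suppose that $[p,p_l]\subset S$ for an earlier term $p$, and let $r=r_{l-1}$.

Fix a smooth $F:\R\to[-1,1]$ with $0\leq F'\leq1$, with $F''$ bounded, and with $F(t)=t$ for $|t|\leq\frac12$. Fix a smooth $G:\R^n\to[0,3]$ with $G=0$ on $B_{1/10}$, $G=3$ outside $B_{1/2}$, and $|DG|\leq8$. The function
$$\phi(z)=p\cdot z+\tau rF\Big(\frac{(p_l-p)\cdot z}{\tau r}\Big)+\tau rG\Big(\frac zr\Big)$$
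satisfies
$$\phi(z)=p_l\cdot z\;\;\textrm{on}\;\;\overline B_{r_l},\qquad\dist(D\phi,[p,p_l])\leq8\tau,\qquad|D^2\phi|\leq\frac{Cb^2}{\tau r}\leq\tau.$$
For $z\in Z$ with $r/2\leq|z|\leq r$, inequality (\ref{dominate}) for $p$ gives
$$w(z)-\phi(z)\leq w_0+b-\tau r<w_0-b\leq\max_{Z\cap\overline B_1}(w-\phi).$$
Hence the maximum of $w-\phi$ over $Z\cap\overline B_r$ is attained at some $y'\in B_{r/2}$. At $y'$ the function $w$ has a $(\tau,1)$-contact with slope $D\phi(y')$. Since the conclusion fails, $|y'|\leq1$. The maximum is therefore at most $w_0+b$, which proves (\ref{dominate}) for $p_l$.

For $l=N$, the point $y'\in\overline B_1$ is a local maximum of $w-p_N\cdot z$ on $Z$. This contradicts the exclusion of $p_N$.
\end{proof}

\section{The Clear Points}

Fix $b=b(\theta)\geq1$ so that $\widehat T_0$ has diameter at most $b\sigma_0$, and $\widehat T_i\cup\Gamma_{i-1}$ has diameter at most $b\sigma_i$ for $i\geq1$. Let $\tau_k=2^{-k}/1600$, and fix $\Lambda\geq4$ with $\Lambda^k\geq C(b)\tau_k^{-12}$ for all $k\geq1$. Define
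$$N_k=8\cdot2^{2^k},\qquad R_0=\sqrt n+1,\qquad R_k=2R_{k-1}(4\Lambda^k)^{N_k}.$$
For $k\geq1$ we have
\begin{equation}\label{growth}
2^{2^k}\leq\log R_k\leq Ck\,2^{2^k}\qquad\textrm{and}\qquad R_{k+1}^3\leq R_k^{N_k}.
\end{equation}
For the last inequality, use $N_{k+1}=N_k^2/8$ and $N_k\geq32$ to get
$$\log R_{k+1}\leq2\log R_k+\tfrac14N_k^2\log(4\Lambda^k)\leq(2+\tfrac14N_k)\log R_k\leq\tfrac13N_k\log R_k.$$

Suppose that a site $z$ is called a \emph{defect} when $\xi_z$ belongs to some given set. A point $y\in\R^n$ is \emph{$0$-clear} if $\overline B_{R_0}(y)$ contains no defect. For $k\geq1$, it is \emph{$k$-clear} if, for at least one of the $N_k$ radii
\begin{equation}\label{annuli}
s=4R_{k-1}(4\Lambda^k)^l,\qquad0\leq l<N_k,
\end{equation}
every point $z$ with $s\leq|z-y|\leq\Lambda^ks$ is $(k-1)$-clear. Note that $\Lambda^ks\leq R_k/2$, so that the property depends only on the sites in $\overline B_{R_k}(y)$.

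For (U) we also use a variant. Let $j\geq1$ and $\delta_j=R_{j+1}^{-7n}$. In the definition \emph{modified at $j$}, a $j$-clear point $y$ must satisfy in addition
\begin{equation}\label{extra}
\xi_z\leq1-2\delta_j\quad\textrm{for all}\;\;z\in\Z^n\cap\overline B_{R_j}(y),
\end{equation}
and the recursion then continues as before.

\begin{prop}\label{clear}
There is $\rho_0=\rho_0(n,\theta)\in(0,1)$ such that, if defects have probability at most $\rho_0$, the following hold almost surely. For all large $k$, every point of $B_{R_{k+1}^3}$ is $k$-clear. For (U), given $J$, the same is true with the definition modified at $k-J$.
\end{prop}

\begin{proof}
Let $\pi_k$ be the supremum over $x$ of the probability that $B_1(x)$ contains a point which is not $k$-clear. We show that, for either definition,
\begin{equation}\label{pik}
\pi_k\leq R_{k+1}^{-4n}.
\end{equation}
A union bound and the Borel-Cantelli lemma then finish the proof. For $k=0$, (\ref{pik}) holds if $\rho_0$ is small.

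Suppose that the annulus condition fails at a point of $B_1(x)$. Then, for each $s$ in (\ref{annuli}), the set $\{s-1\leq|z-x|\leq\Lambda^ks+1\}$ contains a point which is not $(k-1)$-clear. This event has probability at most $R_k^{2n}\pi_{k-1}$, and depends only on the sites with $s/2<|z-x|<2\Lambda^ks$. These $N_k$ sets of sites are disjoint. By independence, the inductive hypothesis and (\ref{growth}), the probability of failure is at most
$$(R_k^{2n}\pi_{k-1})^{N_k}\leq R_k^{-2nN_k}\leq R_{k+1}^{-6n}.$$
If the definition is modified at $k$, then (\ref{extra}) contributes at most a further $2\delta_kR_k^{2n}\leq2R_{k+1}^{-5n}$. In both cases (\ref{pik}) follows.
\end{proof}

We now combine clear points with the geometry of Section 3. Let $d_k=\frac1{200}+8\tau_k$. A contact of \emph{rank $k$ and type $i$} is a $(\tau_k\sigma_i,R_k)$-contact whose slope is within $d_k\sigma_i$ of $T_i$. Since $d_0=\frac1{100}$, a contact of rank $0$ and type $i$ has its slope in $\widehat T_i$. In the next statement $f_0$ denotes any point of $B_{\sigma_0/200}(q_0)$, and either definition of clear points may be used.

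\begin{prop}\label{descent}
Let $k\geq1$. Suppose that $w$ has a contact of rank $k$ and type $i$ at a $k$-clear point $y$, and that $f_i$ is excluded in $B_{R_k/2}(y)$. Then $w$ has a contact of rank $k-1$, and of type $i$ or $\max(i-1,0)$, at a $(k-1)$-clear point $y'$ with $B_{R_{k-1}}(y')\subset B_{R_k/2}(y)$.
\end{prop}

\begin{proof}
Let $p_0$ be the slope of the contact, and join it by a segment to a nearest point $p_1$ of $T_i$. If $i=0$, continue by segments to $q_0$ and $f_0$. If $i\geq1$ and $p_1\in\Sigma_i$, continue along $\Sigma_i$ to $f_i$. Otherwise continue with
$$q_i,\quad h_i^+,\quad h_i^-,\quad q_{i-1},\quad h_{i-1}^+,\quad h_{i-1}^-,\quad g_i,$$
and then along $\Sigma_i$ to $f_i$ in one or two steps. Here $q_{i-1}$ and $g_i$ are convex combinations of earlier terms by (\ref{hull}), and the other points are reached by segments in $T_i\cup T_{i-1}$. In each case we obtain an $S$-route from $p_0$ to $f_i$, with $S$ contained in the closed $d_k\sigma_i$-neighborhood of $T_i\cup T_{\max(i-1,0)}$.

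Let $s$ be a radius in (\ref{annuli}) which shows that $y$ is $k$-clear. Proposition \ref{move}, with parameters $\sigma_i$, $s$, $\tau_k$ and $\Lambda^k$, gives a $(\tau_k\sigma_i,s)$-contact at a point $y'$ with $s<|y'-y|\leq\Lambda^ks/2\leq R_k/4$. This point is $(k-1)$-clear. The contact has the asserted rank and type, because $s\geq R_{k-1}$, the radii $\sigma_i$ are nonincreasing, and $d_k+8\tau_k=d_{k-1}$.
\end{proof}

\section{The Proof of Slow Convergence}

Let $U_p=u^1_p$, so that $u^\ep_p(x,t)=\ep U_p(x/\ep,t/\ep)$. For $t_0>0$ and $|\mu|\leq2$, define
\begin{equation}\label{wdef}
w(y)=\max_{0\leq t\leq t_0}\big(U_p(y,t)+\mu t\big).
\end{equation}
We first show that, if $U_p$ advances too quickly, then $w$ has a contact of high rank.

\begin{prop}\label{start}
Assume (\ref{steady}). There is $C_1$, depending only on $H$ and the chain, with the following property. Let $Z$ be a closed set which meets every closed unit ball, and let $p\in B_{\sigma_i/200}(q_i)$. If $w(x)\geq p\cdot x+C_1R_k$, then $w$ has a contact of rank $k$ and type $i$ at a point $y$ with $|y-x|\leq C_1t_0/(\tau_k\sigma_i)$, and
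\begin{equation}\label{wsub}
H(Dw)\leq V+\mu\quad\textrm{on}\;\;B_{R_k}(y).
\end{equation}
\end{prop}

\begin{proof}
The function $w(z)-p\cdot z$ is $C$-Lipschitz and takes values in $[0,Ct_0]$. Let $y$ maximize
$$w(z)-p\cdot z-\tau_k\sigma_i(R_k^2+|z-x|^2)^{1/2}$$
over $Z$. This gives a $(\tau_k\sigma_i,R_k)$-contact at $y$ with slope within $\tau_k\sigma_i$ of $p$. The maximum is at least $(C_1-C)R_k$. For large $C_1$ this yields the bound on $|y-x|$, and shows that $w(z)>p\cdot z$ on $B_{R_k}(y)$.

At such points the maximum in (\ref{wdef}) is attained at a positive time. If $w-\phi$ has a local maximum there, then $U_p+\mu t-\phi$ has one relative to $\R^n\times(0,t_0]$. The subsolution inequality for $U_p$, which remains valid at the final time, gives (\ref{wsub}).
\end{proof}

We begin with the medium (U). Let $\lambda=\rho_0/3$, and call $z$ a defect if $\xi_z>1-3\lambda$. Let $K=K_0\cup\ldots\cup K_J$ and, for a Hamiltonian $H$, write $h=\max_KH$. Denote by $\mathcal H_J$ the set of $H$ satisfying (\ref{steady}) and
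\begin{equation}\label{open}
\left\{\begin{array}{l}
H<-1\;\textrm{on each}\;M_i,\qquad H>-\lambda\;\textrm{on each}\;\widehat T_i,\qquad H(g_i)>1\;\textrm{for}\;1\leq i\leq J,\\[2pt]
0<h<\lambda,\qquad H<h\;\textrm{on}\;K\setminus B_{1/200}(q_0).
\end{array}\right.
\end{equation}
By Proposition \ref{geom}, and since $g_i\notin K$, the set $\mathcal H_J$ is nonempty. The conditions (\ref{open}) are open for uniform convergence on a fixed ball $B_r$. They are satisfied by a coercive polynomial, obtained by approximating on $B_r$ and adding a large even power of $|p|/2r$.

\begin{prop}\label{main1}
Assume (U) and $n\geq2$. Let $\alpha\in(0,1)$, let $2^{2-J}\leq\alpha$, and let $H\in\mathcal H_J$ and $p\in B_{1/200}(q_J)$. Put $\overline H(p)=h-1$. Then, almost surely, $u^\ep_p(x,t)\to p\cdot x-t\overline H(p)$ locally uniformly and, for all sufficiently small $\ep$,
$$u^\ep_p(0,1)+\overline H(p)\leq-\exp(-|\log\ep|^\alpha).$$
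\end{prop}

\begin{proof}
Since $V^*=1$, taking $\chi=0$ shows that $K\subset Q^*(h-1)$. By Proposition \ref{chainfill}, (\ref{lower}) holds with $\mu=h-1$. It remains to bound $u^\ep_p$ from above.

Given a small $\ep$, define $k$ by $R_k^2\leq1/\ep<R_{k+1}^2$, and let $j=k-J$. Fix $R\geq1$. We claim that, on the event of Proposition \ref{clear} and for $\ep$ small,
\begin{equation}\label{upper1}
u^\ep_p(x,t)\leq p\cdot x-(h-1+\delta_j)t+C_1\ep R_k\quad\textrm{for}\;\;|x|\leq R\;\;\textrm{and}\;\;0<t\leq R.
\end{equation}
Suppose not. Apply Proposition \ref{start} at $x/\ep$, with $Z=\R^n$, $t_0=t/\ep$ and $\mu=h-1+\delta_j$. We obtain a contact of rank $k$ and type $J$ at a point $y_k$ with $|y_k|\leq C2^kR_{k+1}^2<R_{k+1}^3$. This point is $k$-clear for the definition modified at $j$.

We may assume that $\delta_j<\lambda$. Then $V+\mu<1$, so by (\ref{wsub}) and (\ref{open}) the slopes $f_i=g_i$, $1\leq i\leq J$, are excluded in $B_{R_k}(y_k)$. The type decreases by at most one in each application of Proposition \ref{descent}. We can therefore apply it $J$ times, and obtain a contact of rank $j$ at a $j$-clear point $y_j$.

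Let $f_0\in B_{1/200}(q_0)$ satisfy $H(f_0)=h$. By (\ref{extra}), $V+\mu\leq h-\delta_j$ on $B_{R_j/2}(y_j)$. So $f_0$ is also excluded in this ball, and Proposition \ref{descent} now applies to every type. After $j$ further steps we reach a contact at a $0$-clear point $y_0$, with slope $q\in\widehat T_i$ for some $i$. By (\ref{wsub}),
$$H(q)\leq V(y_0)+\mu\leq-3\lambda+h+\delta_j<-\lambda.$$
This contradicts (\ref{open}) and proves (\ref{upper1}).

Since $\ep R_k\leq\sqrt\ep$, the convergence follows from (\ref{lower}) and (\ref{upper1}). By (\ref{growth}),
$$\log(1/\delta_j)\leq C(j+1)2^{2^{j+1}}\qquad\textrm{and}\qquad|\log\ep|^\alpha\geq2^{\alpha2^{j+J}}\geq2^{2^{j+2}}.$$
Thus $\delta_j-C_1\sqrt\ep\geq\exp(-|\log\ep|^\alpha)$ for small $\ep$, and (\ref{upper1}) at $(0,1)$ completes the proof.
\end{proof}

We turn to the medium (B), where the defects are the sites with $\xi_z=1$. Fix an integer $m\geq1$ and a smooth, convex, coercive $H_0\geq0$ which vanishes on $B_1$. Choose smooth functions $0\leq\zeta_i\leq1$, equal to $1$ on $M_i$ and supported in $\widehat M_i$, with $\|\zeta_i\|_{C^m}\leq C\sigma_i^{-m}$. Define
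\begin{equation}\label{ham}
H=H_0-\sum_{i\geq0}\eta_i\zeta_i,\qquad\eta_i=\sigma_i^{m+1}.
\end{equation}
Then $\|H-H_0\|_{C^m}\leq C\sum_i\sigma_i$, which tends to zero as $i_0\to\infty$. We take $i_0$ so large that $\eta_0\leq\frac1{10}$ and that all $K_i$ and $\widehat M_i$ lie in $B_{1/10}$.

\begin{prop}\label{main2}
Assume (B) with $\rho\leq\rho_0$, and let $H$ be given by (\ref{ham}). Almost surely, for each nonzero $u_0\in C^2_c(\R^n)$ there is $c>0$ such that, with $\underline u=\liminf_{\ep\to0}u^\ep$ and for all sufficiently small $\ep$,
$$\sup_{\R^n\times[0,1]}(\underline u-u^\ep)\geq\left\{\begin{array}{ll} c\,(\log\log\log\frac1\ep)^{-4(m+1)} & \textrm{if}\;\;n\geq3,\\[3pt] c\,(\log\log\frac1\ep)^{-2(m+1)\log_2(1+\theta)} & \textrm{if}\;\;n=2.\end{array}\right.$$
The supremum may be restricted to a compact set depending only on $u_0$.
\end{prop}

Since $\theta$ may be taken arbitrarily small, this gives (\ref{intro2}).

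\begin{proof}
\emph{The limiting speed.} Let $p\in K_0\cup\ldots\cup K_k$, and let $s\in[0,\frac15]$ be the largest number for which $p+se_n$ belongs to this union. Then $p+se_n\in M_l$ for some $l\leq k$, so $H(p+se_n)\leq-\eta_k$. Choose a $1$-periodic $C^1$ function $\gamma\leq0$ with $|\gamma'|\leq s$, and with $\gamma'=s$ within distance $\frac18$ of $\Z$. Since $H\leq0$ on $B_1$ and $\sin^2(\pi/8)>\frac1{10}$, we have
$$H(p+\gamma'(y_n)e_n)\leq V^*(y)-\eta_k\quad\textrm{on}\;\;\R^n.$$
Thus $p\in Q^*(-\eta_k)$. By Proposition \ref{chainfill} and (\ref{lower}), almost surely and for all $k$,
\begin{equation}\label{lower2}
\liminf_{\ep\to0}u^\ep_{q_k}(x,t)\geq q_k\cdot x+\eta_kt.
\end{equation}

\emph{The speed at finite scales.} Define $k$ by $R_k^2\leq1/\ep<R_{k+1}^2$, and fix $R\geq1$. We claim that, on the event of Proposition \ref{clear} and for $\ep$ small,
\begin{equation}\label{upper2}
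u^\ep_{q_k}(x,t)\leq q_k\cdot x+(C_1+1)\sqrt\ep\quad\textrm{for}\;\;|x|\leq R\;\;\textrm{and}\;\;\ep\leq t\leq1.
\end{equation}
Suppose not. Apply Proposition \ref{start} at $x/\ep$, with $t_0=t/\ep$, $\mu=-1/t_0$ and $Z=\{V=0\}$. This set contains the hyperplanes $\{y_n\in\Z\}$. We obtain a contact of rank $k$ and type $k$ at a point $y_k$ with $|y_k|\leq C^kR_{k+1}^2<R_{k+1}^3$. This point is $k$-clear.

We check that each $f_i$, $i\geq1$, is excluded in $B_{R_k}(y_k)$. Let $z\in Z$ lie in this ball. By (\ref{wsub}), $H(Dw)<0$ almost everywhere near $z$, and so $Dw\in\bigcup_l\widehat M_l$ there. By (\ref{quadrant}), the function $y\mapsto w(y)-f_i\cdot y$ is strictly increasing near $z$ in the directions $e_{n-1}$ and $e_n$. If $z_n\in\Z$, then $Z$ contains the line through $z$ in the direction $e_{n-1}$. If $z_n\notin\Z$, the product form of $\varphi$ shows that $Z$ contains an open segment through $z$ in the direction $e_n$. In neither case is $z$ a local maximum on $Z$.

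Proposition \ref{descent} can now be applied $k$ times, since the type is never smaller than the rank. We reach a contact with slope $q\in\widehat T_i$ at a $0$-clear point. Such a point is interior to $Z$, so (\ref{wsub}) gives $H(q)<0$. But $H=H_0\geq0$ on $\widehat T_i$ by Proposition \ref{geom}. This proves (\ref{upper2}).

\emph{General initial data.} Let $B_R$ contain the support of $u_0$. For small $p$, the function $u_0(x)-p\cdot x$ has an interior maximum or minimum in $B_R$. Since $q_k\to0$, for large $k$ there is $x_k\in B_R$ with $Du_0(x_k)=q_k$. By finite speed of propagation there is $C_2\geq1$ such that, for all $\ep',t>0$,
$$\big|\big(u^{\ep'}(x_k,t)-u_0(x_k)\big)-\big(u^{\ep'}_{q_k}(x_k,t)-q_k\cdot x_k\big)\big|\leq C_2t^2.$$
Let $k$ correspond to $\ep$ as above, and let $t_k=\eta_k/4C_2$. By (\ref{growth}), $2^k\leq\log_2|\log\ep|$. In particular $\ep\leq t_k\leq1$ and $\sqrt\ep=o(\eta_k^2)$. Then (\ref{lower2}) and (\ref{upper2}) yield
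$$\underline u(x_k,t_k)-u^\ep(x_k,t_k)\geq\eta_kt_k-2C_2t_k^2-(C_1+1)\sqrt\ep\geq c\,\sigma_k^{2(m+1)}.$$
The result follows from (\ref{radii}) and the bound on $2^k$.
\end{proof}

\section{The Failure of Homogenization}

We finally consider, for $n\geq1$ and a bounded Lipschitz Hamiltonian $H$,
\begin{equation}\label{visc}
\left\{\begin{array}{ll} u^\ep_t-\ep\Delta u^\ep+H(Du^\ep)=V(\frac x\ep) & \textrm{on}\;\;\R^n\times(0,\infty),\\ u^\ep=u_0 & \textrm{on}\;\;\R^n\times\{0\}.\end{array}\right.
\end{equation}
The potential is given by (\ref{pot}) with $\int\varphi=1$. Let $\overline\xi=\mathbb E\xi_0$ and $\kappa=\sup H-\inf H$, and assume that
\begin{equation}\label{small}
\PP(\xi_0\geq\overline\xi+\kappa)>0\qquad\textrm{and}\qquad\PP(\xi_0\leq\overline\xi-\kappa)>0.
\end{equation}
For any nondegenerate law, this holds when $\kappa$ is small. Call $c$ an \emph{asymptotic value} of $H$ if, for each $M\geq1$, there are arbitrarily large $\ell$ such that $|H(p)-c|\leq1/M$ whenever $\ell/M\leq|p|\leq M\ell$. For the Hamiltonian in (\ref{intro3}), every $c\in[-a,a]$ is an asymptotic value.

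\begin{prop}\label{main3}
Assume (\ref{small}), and let $c$ be an asymptotic value of $H$. There is a deterministic sequence $\ep_j\to0$ such that, almost surely and for every $u_0\in\BUC(\R^n)$, the solutions of (\ref{visc}) satisfy
$$u^{\ep_j}(x,t)\to u_0(x)+(\overline\xi-c)t\quad\textrm{locally uniformly on}\;\;\R^n\times[0,\infty).$$
In particular, (\ref{visc}) does not homogenize if $H$ has two asymptotic values.
\end{prop}

\begin{proof}
We construct subsolutions whose gradient is of order $\ell$ everywhere except on a rare patch where $V$ is large. Fix $\delta\in(0,1)$. The parameters $A$, $\beta$, $s$ and $\ell$ will be chosen in this order.

\emph{Averaging.} Let $\vartheta$ be a smooth radial probability density supported in $B_1$. Let $G$ be the difference between the fundamental solution of $-\Delta$ and its convolution with $\vartheta$. Then $G\in W^{1,1}(\R^n)$ is supported in $\overline B_1$. Put $\vartheta_\ell=\ell^{-n}\vartheta(\cdot/\ell)$ and $G_\ell=\ell^{2-n}G(\cdot/\ell)$. If $f$ is bounded and Lipschitz, then $G_\ell*f\in C^2$ and
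$$-\Delta(G_\ell*f)=f-\vartheta_\ell*f.$$

Fix a smooth $0\leq g\leq1$ supported in $B_2$, with $g=1$ on $B_1$. For $x\in\Z^n$ and $s\in(0,1)$, let $g_x=g((\cdot-x)/s\ell)$. Let $V_x$ be the potential obtained by replacing $\xi_z$ with $\overline\xi+\kappa g_x(z)$ for $z\in B_{2s\ell}(x)$, and set
$$f_x=V_x-\overline\xi-\kappa g_x,\qquad\chi_x=G_\ell*f_x.$$
Then $|\chi_x|\leq C_0\ell^2$ and $|D\chi_x|\leq C_0\ell$, with $C_0$ independent of the parameters. Let $A=2n(C_0+1)/\delta$.

The mean of $\vartheta_\ell*V(y)$ tends to $\overline\xi$ uniformly in $y$, and $|D(\vartheta_\ell*V)|\leq C/\ell$. By Hoeffding's inequality, a deviation from the mean of size $\delta/2$ at a given point has probability at most $2\exp(-\delta^2\ell^n/C)$. So there is $\beta>0$ such that, with $L=\exp(\beta\ell^n)$ and with probability tending to one as $\ell\to\infty$,
\begin{equation}\label{avg}
|\vartheta_\ell*V-\overline\xi|\leq\delta\quad\textrm{on}\;\;B_{L^2}.
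\end{equation}
For large $\ell$, the bounded function $f_x-(V-\overline\xi)$ is supported in $B_{3s\ell}(x)$. If $s$ is small, (\ref{avg}) therefore implies $|\vartheta_\ell*f_x|\leq\delta+Cs^n\leq2\delta$ on $B_{L^2}$.

\emph{Seeds.} Call $x\in\Z^n$ a seed if
$$\xi_z\geq\overline\xi+\kappa\;\;\textrm{for}\;\;z\in B_{2s\ell}(x),\qquad\textrm{and}\qquad|D\chi_x|\leq\frac{\delta s\ell}{4n}\;\;\textrm{on}\;\;B_{A\ell}(x).$$
The two conditions involve disjoint sets of sites. The first has probability at least $\exp(-Cs^n\ell^n)$. For the second, the law of large numbers shows that the integral of $f_0(\ell\,\cdot)$ against any $L^1$ function tends to zero in probability. The convergence is uniform on compact subsets of $L^1$, because $f_0$ is bounded. Since $\ell^{-1}D\chi_0(\ell\,\cdot)=DG*f_0(\ell\,\cdot)$, the second condition has probability tending to one.

We now fix $s$ so small that seeds have probability at least $L^{-1/4}$ for large $\ell$. Being a seed depends only on the sites within distance $(A+2)\ell$. A ball of radius $\sqrt L$ thus contains at least $L^{1/3}$ independent candidates. Hence, with probability tending to one,
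\begin{equation}\label{dense}
\textrm{every point of}\;B_{L^{3/2}}\;\textrm{is within distance}\;\sqrt L\;\textrm{of a seed.}
\end{equation}

\emph{The subsolution.} Let $\Phi(y)=-\frac{\delta A}n(A^2+|y|^2)^{1/2}$, so that
$$-\Delta\Phi\leq\delta\qquad\textrm{and}\qquad\frac\delta{2n}\min(|y|,A)\leq|D\Phi(y)|\leq\frac{\delta A}n.$$
For a seed $x$, define $w_x=\ell^2\Phi((\cdot-x)/\ell)+\chi_x$. By the seed condition in $B_{A\ell}(x)$ and the choice of $A$ outside it,
$$\frac{\delta s\ell}{4n}\leq|Dw_x|\leq\frac{2\delta A\ell}n\quad\textrm{on}\;\;\R^n\setminus B_{s\ell}(x).$$
Since $c$ is an asymptotic value, there are arbitrarily large $\ell$ for which $|H-c|\leq\delta$ on this range of slopes. On $B_{s\ell}(x)$ we have $g_x=1$ and use $H\leq c+\kappa$. So $H(Dw_x)\leq c+\delta+\kappa g_x$ everywhere. At a seed $V_x\leq V$, and hence $-\Delta w_x\leq V-\overline\xi-\kappa g_x+3\delta$ on $B_{L^2}$. Adding these inequalities gives
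\begin{equation}\label{seedsub}
-\Delta w_x+H(Dw_x)\leq V-\overline\xi+c+4\delta\quad\textrm{on}\;\;B_{L^2}.
\end{equation}
We also have
$$-C(\delta)\ell(\ell+|y-x|)\leq w_x(y)-C_0\ell^2\leq-\ell|y-x|.$$

\emph{Comparison.} Let $\ep=1/L$ and $U(y,t)=Lu^\ep(y/L,t/L)$. Suppose that $u_0$ and its Lipschitz constant are bounded by $1/\delta$, that (\ref{avg}) and (\ref{dense}) hold, and that $\ell$ is large depending on $\delta$. For $t\leq L/\delta$ we have $|U|\leq C(\delta)L$. Given $|y_0|\leq L/\delta$, choose a seed $x$ with $|x-y_0|\leq\sqrt L$. By (\ref{seedsub}), the function
$$U(x,0)+w_x(y)-C_0\ell^2+(\overline\xi-c-4\delta)t$$
is a subsolution on $B_{L^2}\times(0,L/\delta]$ of the equation solved by $U$. It lies below $U$ at $t=0$ because $\ell\geq1/\delta$. On the lateral boundary it is at most $C(\delta)L-\ell L^2/2$, and so it lies below $U$ there as well. We apply the comparison principle, evaluate at $y_0$ and rescale. Since $C(\delta)\ell/\sqrt L\leq\delta$, this gives
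$$u^\ep\geq u_0+(\overline\xi-c-4\delta)t-\delta\quad\textrm{on}\;\;B_{1/\delta}\times[0,1/\delta].$$

The function $-u^\ep$ solves (\ref{visc}) with Hamiltonian $-H(-p)$ and potential $-V$. The same argument, with a common choice of the parameters, therefore gives the corresponding upper bound. For $\delta=1/j$, choose $\ell\geq j$ so that the events used in both bounds hold with probability at least $1-2^{-j}$, and let $\ep_j=1/L$. These events do not depend on $u_0$. The Borel-Cantelli lemma proves the result for bounded Lipschitz $u_0$, and the $L^\infty$ contraction property extends it to $\BUC(\R^n)$.
\end{proof}

\end{document}
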